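\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\tpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}\noindent{\bf \thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}\noindent{\bf \thesubsection.} {\em #1.} }
\newcommand{\bpf}{\noindent {\em Proof. }}
\newcommand{\epf}{\qed\vspace{6pt}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\acn}{\operatorname{acn}}
\newcommand{\asn}{\operatorname{asn}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}

\begin{document}
\pagestyle{plain}
\title{The affine covering number, the Chow ring, and the moduli space of curves}
\author{Claude}
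\date{Autonomous unpublished manuscript}

\begin{abstract}
A cover by few affine open sets forces products of divisors to vanish. We prove a converse. In characteristic zero, let $X$ be nonsingular and projective over an affine base, with fibers of dimension at most $d$, and suppose the $r$th power of a relatively ample class is torsion in the Chow ring, where $r\geq 3$. Then $X$ is a union of $r+d$ affine open sets, whatever its dimension. From the known vanishing of tautological classes we deduce that the morphism $M_g\to\PP^{g-2}$ predicted by Looijenga's covering conjecture exists up to $\A^1$-homotopy, and that over any affine subvariety of $M_g$ the space $M_{g,n}$ is a union of $g+1$ affine open sets, one more than predicted. The conjecture itself is not proved.

We also settle two problems of Roth and Vakil. Nonsingular proper threefolds can have arbitrarily large affine covering number, and a complex scheme $X$ has the homotopy type of a finite complex of dimension at most $\dim X+\asn X$.
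\end{abstract}
\maketitle
\tableofcontents

{\parskip=8pt

\section{Introduction}

Roth and Vakil \cite{RV} compare two measures of how far a scheme $X$ is from being affine. The {\em affine covering number} $\acn X$ is the least $q$ such that $X$ is a union of $q+1$ affine open sets. The {\em affine stratification number} $\asn X$ is the least $q$ for which there are closed subsets $X=X_0\supseteq\cdots\supseteq X_{q+1}=\emptyset$ with every $X_i\setminus X_{i+1}$ affine. The second is at most the first. Behind both is Looijenga's conjecture that
\begin{equation}\label{conj}
\acn M_g\leq g-2,\qquad \acn M_{g,n}\leq g-1\quad (n\geq 1).
\end{equation}

One reason to believe \eqref{conj} is that it would explain the vanishing of products of divisors in the tautological ring \cite{L,GV}. The conjecture for $M_g$ is known for $g\leq 5$, by explicit constructions \cite{FP}. For a general quasiprojective scheme, the upper bound on $\acn$ given in \cite{RV} is the dimension. Our main purpose is to run the heuristic backwards, and to construct affine covers from vanishing theorems.

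Schemes are separated and of finite type over an algebraically closed field $k$, which has characteristic zero except in Section~\ref{three}.

\epoint{Definition} Let $L$ be a line bundle on a quasiprojective scheme $X$. Let $\nu(L)$ be the least $r$ such that $(1-[L])^r=0$ in $K_0(X)\otimes\Q$. Let $\gamma(L)$ be the least $r$ such that some positive power of $L$ is generated by $r$ global sections.

If $X$ is nonsingular, the Chern character shows that $\nu(L)$ is the least $r$ with $c_1(L)^r=0$ in $\CH^r(X)\otimes\Q$.

\tpoint{Theorem}\label{main}{\em Let $X\to S$ be a projective morphism to an affine scheme, with fibers of dimension at most $d$, and let $L$ be relatively ample. Then
$$\nu(L)\leq\gamma(L)\leq\max(\nu(L),3)+d\qquad\text{and}\qquad\acn X\leq\gamma(L)-1.$$}

The dimension of $X$ does not appear. In the case $d=0$, the theorem says that for $r\geq3$ a line bundle on an affine scheme has a power generated by $r$ sections if and only if $(1-[L])^r$ is torsion. The closest earlier results concern $L$ itself, with the number of generators near the dimension. They are due to Murthy \cite{Mu} and to Asok, Opie, Shin and Syed \cite{AOSS}. Like the latter authors we use motivic obstruction theory. The essential input is the rational computation of motivic spheres by Asok, Fasel and Hopkins \cite{AFH}.

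For nonsingular fibrations of Picard rank one over an affine base, it follows that the Chow ring determines $\acn X$ up to an error of $\asn X$ (Corollary~\ref{rankone}). For moduli of curves we obtain the following. If $S\subset M_g$, write $M_{g,n}|_S$ for its preimage.

\tpoint{Theorem}\label{moduli}{\em
\begin{enumerate}
\item[(a)] Let $g\geq 4$. Some positive power of the Hodge line bundle is generated by $g-1$ sections after pullback to any affine scheme over $M_g$.
\item[(b)] Let $g\geq 3$ and $n\geq1$. For every locally closed affine subvariety $S\subset M_g$, we have $\acn M_{g,n}|_S\leq g$.
\item[(c)] Let $k=\C$ and $g\geq 7$. There is an affine open $S\subset M_g$ such that $X=M_{g,1}|_S$ has $\acn X\geq g/3$, although $\asn X=1$ and a finite cover of $X$ is a union of two affine open sets.
\end{enumerate}}

Part (a) is the form that \eqref{conj} takes up to $\A^1$-homotopy. It extends to all the partial compactifications considered in \cite{RV} (Theorem~\ref{motivic}). In (b), the conjecture predicts $g-1$. Part (c) shows that the bound in (b) has the right order of growth, and that it cannot be derived from stratifications or finite covers alone. We do not prove \eqref{conj}; Section~\ref{left} says what is missing.

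The remaining two theorems settle the question and the conjecture about general schemes that were left open in \cite[Section~4]{RV}.

\tpoint{Theorem}\label{threefold}{\em For all positive integers $N$ and $r$, in any characteristic, there is a nonsingular proper rational threefold $X$ with $\acn X\geq N$ in which every set of $r$ points has an affine neighborhood.}

The earlier examples with large $\acn$ were reducible (Starr) or singular (Roth and Vakil). Three is the smallest possible dimension, as nonsingular surfaces are quasiprojective.

\tpoint{Theorem}\label{homotopy}{\em If $k=\C$, then $X(\C)$ is a union of $\asn X+1$ Stein open sets, and is homotopy equivalent to a finite complex of dimension at most $\dim X+\asn X$.}

The dimension bound is quoted in \cite[Proposition~0.2]{Mon} with a reference to \cite{RV}, where it is a conjecture. Mondello proves there by another method the bounds it suggests for moduli of curves.

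Section~\ref{gen} treats Theorem~\ref{main} for affine schemes, and Section~\ref{bound} completes its proof. Sections~\ref{three} and~\ref{top} prove Theorems~\ref{threefold} and~\ref{homotopy}, and are independent of the rest. Section~\ref{ms} concerns moduli of curves.

\section{Generating powers of a line bundle on an affine scheme}\label{gen}

Fix $r\geq 3$ and put $F=\A^r\setminus 0$. To generate $L$ by $r$ sections, we try to lift its classifying map along the map $\PP^{r-1}\to B\Gm$ that classifies $\oh(1)$. The $\A^1$-homotopy fiber of this map is $F$. We will see that all the obstructions are torsion, and that each can be removed by raising $L$ to a power.

\epoint{Results used from $\A^1$-homotopy theory} Sheaves and cohomology are taken in the Nisnevich topology. Write $\pi_i$ for the $i$th $\A^1$-homotopy sheaf of $F$, based at $(1,\dots,1)$.
\begin{enumerate}
\item[(H1)] \cite[Chapter~6]{M} The $\A^1$-homotopy sheaves of a space in degrees at least $2$ are strictly $\A^1$-invariant, and $\A^1$-localization of complexes of sheaves preserves connectivity. The space $F\simeq S^{r-1}\wedge\Gm^{\wedge r}$ is $\A^1$-$(r-2)$-connected, and $\pi_{r-1}=\mathbf K^{MW}_r$. A scalar $u$ acts on this sheaf by $\langle u^r\rangle$. Pointed self-maps of $F$ are classified by their degree in $GW(k)=\Z$.

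\item[(H2)] \cite[Introduction and Section~5]{AFH} Since $k$ is not formally real, the fundamental class $F\to K(\Z(r),2r-1)$ is a rational $\A^1$-equivalence. Thus $\pi_i\otimes\Q$ is the motivic cohomology sheaf $\mathcal H^{2r-1-i}(\Q(r))$.

\item[(H3)] \cite[Appendix~B]{M}, \cite[Section~6.1]{AF} The map $\PP^{r-1}\to B\Gm$ has a functorial Moore--Postnikov tower $\cdots\to P_i\to\cdots\to P_{r-2}=B\Gm$. Let $L$ be a line bundle on a nonsingular $W$. A lift of its classifying map to $P_{i-1}$ lifts to $P_i$ if and only if a natural class in $H^{i+1}(W,\pi_i(L))$ vanishes. Here $\pi_i(L)$ is $\pi_i$ twisted by $L$ through the action of $\Gm$. For $i$ large in terms of $\dim W$, a lift to $P_i$ lifts to $\PP^{r-1}$ in the $\A^1$-homotopy category.

\item[(H4)] \cite[Theorem~8.1]{M}, \cite{AHW} On a nonsingular affine scheme, two vector bundles of rank $r$ with $\A^1$-homotopic classifying maps to $BGL_r$ are isomorphic.
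\end{enumerate}

Let $\varphi_a:F\to F$ raise every coordinate to the $a$th power. It is equivariant for the map $u\mapsto u^a$ of $\Gm$. Hence it acts on $\PP^{r-1}\to B\Gm$ and on the tower, and takes lifts of $L$ to lifts of $L^a$. The next lemma is the motivic analogue of Sullivan's description of a rational sphere as a telescope.

\tpoint{Lemma}\label{telescope}{\em For every $i$, the colimit of $\pi_i\xrightarrow{\varphi_2}\pi_i\xrightarrow{\varphi_3}\pi_i\xrightarrow{\varphi_4}\cdots$ is a sheaf of $\Q$-vector spaces.}

\bpf Let $Y$ be the homotopy colimit of the corresponding sequence of $\A^1$-localizations of $F$. It is $\A^1$-local and simply connected, and its homotopy sheaves $\pi_i(Y)$ are the colimits in question. Write $\widetilde C$ for reduced chains. Call a complex of sheaves {\em rational} if every positive integer acts invertibly on its $\A^1$-localization.

The degree of $\varphi_a$ is $a^r$, as one reads off from \'etale cohomology. Since $F$ is a suspension, (H1) shows that $\varphi_a$ acts by $a^r$ on the reduced $\A^1$-homology of $F$. So $\widetilde C(Y)$ is rational.

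Suppose by induction that $\pi_j(Y)$ is a sheaf of $\Q$-vector spaces for $j<i$. The stalks of the Postnikov truncation $Y_{<i}$ are then simply connected rational spaces, so $\widetilde C(Y_{<i})$ is rational. Therefore the cone $K$ of $\widetilde C(Y)\to\widetilde C(Y_{<i})$ is rational. The relative Hurewicz theorem, applied on stalks, gives a triangle
$$\tau_{\geq i+2}K\longrightarrow K\longrightarrow\pi_i(Y)[i+1].$$
By (H1), the last term is $\A^1$-local, and the localization of the first has no homology in degrees below $i+2$. So $\pi_i(Y)$ is a homology sheaf of the localization of $K$, and is a sheaf of $\Q$-vector spaces. \epf

\tpoint{Lemma}\label{torsion}{\em Let $W$ be nonsingular and affine, and suppose $c_1(L)^r$ is torsion. Then every obstruction class in {\em (H3)} is torsion.}

\bpf Consider first $i=r-1$. The kernel $\mathbf I^{r+1}$ of $\mathbf K_r^{MW}\to\mathbf K^M_r$ is killed by $2$, because $-1$ is a square. Also $\Gm$ acts trivially on $\mathbf K^M_r$. So by Bloch's formula, the obstruction group tensored with $\Q$ is $\CH^r(W)\otimes\Q$. Since $W$ is affine, $L$ is the pullback of $\oh(1)$ from some $\PP^N$. By naturality the obstruction is pulled back from $\CH^r(\PP^N)\otimes\Q$, so it is a multiple of $c_1(L)^r$.

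For $i\geq r$ we show that the whole obstruction group is torsion. By (H2), the sheaf $\pi_i\otimes\Q$ has a Gersten resolution \cite[Lecture~24]{MVW}. Its local cohomology at a point $x$ of codimension $c$ is concentrated in degree $c$, where it equals
$$H^{2r-1-i-c}(k(x),\Q(r-c)).$$
This is zero for $c>r$. The twisted sheaf $\pi_i(L)\otimes\Q$ is Zariski locally isomorphic to $\pi_i\otimes\Q$, so it too has no local cohomology in degrees above $r$. The coniveau spectral sequence gives $H^j(W,\pi_i(L))\otimes\Q=0$ for $j>r$, and in particular for $j=i+1$. \epf

\tpoint{Proposition}\label{affine}{\em Let $L$ be a line bundle on an affine scheme $Z$. If $\nu(L)\leq r$, then $\gamma(L)\leq r$.}

\bpf We first take $Z=W$ nonsingular. Suppose that some power $L^m$ has been lifted to $P_{i-1}$, and let $o$ be the next obstruction. It is torsion by Lemma~\ref{torsion}. Consider the sequence of sheaves
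$$\pi_i(L^m)\xrightarrow{\varphi_2}\pi_i(L^{2m})\xrightarrow{\varphi_3}\pi_i(L^{6m})\xrightarrow{\varphi_4}\cdots.$$
Locally on $W$ this is the sequence of Lemma~\ref{telescope}, so its colimit is a sheaf of $\Q$-vector spaces. Cohomology commutes with the colimit. Hence $\varphi_{a*}o=0$ for some $a$, and $L^{am}$ lifts to $P_i$.

After finitely many steps, we have an $\A^1$-homotopy class $W\to\PP^{r-1}$ under which $\oh(1)$ pulls back to a positive power $L^m$. The bundle $\oh(1)^{\oplus r}$ has a nowhere vanishing section. So it has a trivial summand of rank one on an affine Jouanolou torsor over $\PP^{r-1}$, and its classifying map factors through $BGL_{r-1}$ up to $\A^1$-homotopy. By (H4), $(L^m)^{\oplus r}$ has a trivial summand of rank one on $W$. The components of a generator of this summand are $r$ sections generating $L^m$.

Now let $Z$ be arbitrary. Choose $e>0$ with $e(1-[L])^r=0$ in $K_0(Z)$. Write $e(1-t)^r=P(t)-Q(t)$, where $P$ and $Q$ have nonnegative coefficients. Let $P(L)$ and $Q(L)$ be the corresponding direct sums of powers of $L$. They are stably isomorphic, and after adding a constant to both $P$ and $Q$ they are isomorphic.

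The bundle $L$ is pulled back from the tautological line bundle $\mathcal L$ on the variety $J$ of idempotent matrices of rank one, of some size. This variety is nonsingular and affine. So is the scheme $W\to J$ of isomorphisms $P(\mathcal L)\cong Q(\mathcal L)$, and $Z\to J$ lifts to $W$. On $W$ we have $e(1-[\mathcal L])^r=0$. Apply the first part to $W$ and pull back the sections. \epf

\section{Bounding the affine covering number}\label{bound}

\tpoint{Lemma}\label{cut}{\em Let $X\to S$, $L$ and $d$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item[(a)] There are $d$ sections of positive powers of $L$ whose common zero scheme $Z$ is finite over $S$. In particular $Z$ is affine and $\asn X\leq d$.
\item[(b)] For such a $Z$, we have $\acn X+1\leq\gamma(L)\leq\gamma(L|_Z)+d$.
\end{enumerate}}

Part (a) is standard; see \cite{GLL} for much more general statements.

\bpf (a) Suppose $d>0$, and embed $X$ in $\PP^N\times S$ by a power of $L$. Let $H$ be the space of forms of degree $e$ on $\PP^N$. The forms vanishing on a given irreducible variety of positive dimension have codimension at least $e+1$ in $H$. So the closed set of pairs $(s,f)\in S\times H$ with $\dim(X_s\cap V(f))=d$ has dimension at most $\dim S+\dim H-e-1$. For $e\geq\dim S$ it does not dominate $H$, and a general $f$ lowers the fiber dimension. Repeating this gives $f_1,\dots,f_d$. The nonvanishing locus of a section of a positive power of $L$ is affine, so the closed sets $V(f_1,\dots,f_i)$ give an affine stratification.

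(b) The same remark gives the first inequality. For the second, take $\gamma(L|_Z)$ sections generating $L^m|_Z$. Replacing them by powers, we may assume $m$ is as large and divisible as we like. They then extend to $X$ by Serre vanishing. Together with suitable powers of the $f_i$, the extensions generate $L^m$. \epf

\epoint{Proof of Theorem~\ref{main}} If $L^m$ is generated by $r$ sections, their Koszul complex gives $(1-[L^{-m}])^r=0$. Since $1-[L]$ is nilpotent, it differs from $1-[L^{-m}]$ by a unit of $K_0(X)\otimes\Q$. Hence $\nu(L)\leq\gamma(L)$. For the other inequalities, take $Z$ as in Lemma~\ref{cut}. Then $\nu(L|_Z)\leq\nu(L)$, and Proposition~\ref{affine} applies to $Z$ with $r=\max(\nu(L),3)$. \epf

\tpoint{Lemma}\label{lower}{\em Let $X$ be an integral quasiprojective scheme, and let $X^\circ$ be a nonempty nonsingular open subset covered by proper curves. If $\Pic(X^\circ)\otimes\Q$ is spanned by $L$, then $\acn X\geq\nu(L)-1$.}

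\bpf Let $U_0,\dots,U_q$ be nonempty affine open sets covering $X$. Their complements have pure codimension one \cite[Section~2]{RV}, so they restrict to Cartier divisors $D_i$ on $X^\circ$. A proper curve in $X^\circ$ through a point of $U_i$ meets $D_i$ and is not contained in it. So $D_i$ is a nonzero rational multiple of $c_1(L)$. As $D_0\cap\cdots\cap D_q=\emptyset$, we get $c_1(L)^{q+1}=0$ in $\CH(X^\circ)\otimes\Q$. \epf

\tpoint{Corollary}\label{rankone}{\em Let $X$ be a nonsingular variety, projective over an affine variety, whose nonempty fibers all have positive dimension. Suppose a relatively ample $L$ spans $\Pic(X)\otimes\Q$, and $\nu(L)\geq3$. Then
$$\nu(L)-1\ \leq\ \acn X\ \leq\ \nu(L)-1+\asn X.$$}

\bpf A proper subscheme of $X$ has dimension at most $\asn X$ \cite[Section~4]{RV}, so we may take $d=\asn X$ in Theorem~\ref{main}. The lower bound is Lemma~\ref{lower}. \epf

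\epoint{Examples} {\em (a)} Let $A$ be an abelian scheme of relative dimension $g\geq2$ over a nonsingular affine base. Let $L$ be relatively ample, symmetric, and trivial along the zero section. Pullback by $[n]$ multiplies $c_1(L)^{g+1}$ by $n^{2g+2}$, while its only eigenvalues on $\CH(A)\otimes\Q$ are among $1,n,\dots,n^{2g}$ \cite{DM}. So $\nu(L)\leq g+1$, and $\acn A\leq 2g$ however large the base is.

{\em (b)} Let $X$ be the variety of pairs $\ell\subset\Pi$, where $\ell$ is a line and $\Pi$ is a nondegenerate plane in a symplectic vector space of dimension $2m$. It is a $\PP^1$-bundle over the affine variety of such planes, so $\asn X=1$. It is also an affine bundle over $\PP^{2m-1}$, so it has the same Chow ring, and $\acn X=2m-1$. Thus the vanishing of products of divisors is a consequence of bounded $\acn$ that does not follow from bounded $\asn$.

\section{Nonsingular threefolds with large affine covering number}\label{three}

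As in Hironaka's example and its variant in \cite{RV}, we blow up curves in $\PP^3$ in an order that varies from point to point. Here the curves meet three at a time, and every center is nonsingular. Each affine open set will determine a linear order on the curves, and we arrange that many orders are needed.

Say that a linear order $\prec$ {\em respects} an ordered triple $(i,j,l)$ if $i\prec j\prec l$. The next lemma is proved by Erd\H{o}s's deletion method, in the manner of \cite{NR}.

\tpoint{Lemma}\label{orders}{\em Given $N$ and $r$, there are an integer $m$ and a set $\cT$ of ordered triples of distinct elements of $\{1,\dots,m\}$ such that
\begin{enumerate}
\item[(a)] for any $N$ linear orders, some triple in $\cT$ is respected by none of them, and
\item[(b)] any $r$ triples in $\cT$ are respected by a single linear order.
\end{enumerate}}

\bpf Apply the Erd\H{o}s--Szekeres theorem on monotone subsequences repeatedly. This gives an $m_0$ such that any $N$ linear orders on $m_0$ elements agree up to reversal on some three of them. Listing these three with the wrong element in the middle gives a triple respected by none of the orders. By averaging over subsets of size $m_0$, any $N$ orders on $\{1,\dots,m\}$ miss at least $\delta m^3$ triples, where $\delta>0$ does not depend on $m\geq m_0$.

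Choose each triple independently with probability $m^{-2+\epsilon}$, where $\epsilon=1/(2r)$. For $N$ given orders, Chernoff's inequality shows that the probability of choosing fewer than $\delta m^{1+\epsilon}/2$ missed triples is at most $\exp(-\delta m^{1+\epsilon}/8)$. There are only $(m!)^N$ choices of orders. So with probability tending to $1$, every choice of $N$ orders misses more than $m$ chosen triples.

Call a set of $s$ triples {\em dense} if $1\leq s\leq r$ and they involve at most $2s$ elements. The expected number of dense sets of chosen triples is $O(m^{r\epsilon})=O(m^{1/2})$. So with probability tending to $1$ there are fewer than $m$. Delete one triple from each, and let $\cT$ be what remains. Then (a) holds.

For (b), draw arrows $i\to j\to l$ for each of the given triples. Suppose there is a directed cycle, using arrows from exactly $s$ triples. The $2s$ arrows of these triples form a connected graph containing a cycle. It has at most $2s$ vertices, so these triples are dense, which is impossible. The arrows therefore extend to a linear order. \epf

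\epoint{Construction} For each $t=(i,j,l)\in\cT$ choose a point $p_t\in\PP^3$, with the points distinct. Choose three distinct coplanar tangent directions at $p_t$, labeled $i$, $j$ and $l$. For $i=1,\dots,m$ in turn, let $C_i$ be the intersection of two general surfaces of large degree containing the tangent vectors labeled $i$. By Bertini's theorem the $C_i$ are nonsingular and irreducible, they meet only at the points $p_t$, and exactly three pass through each $p_t$.

Over $\PP^3\setminus\{p_s:s\neq t\}$, blow up the strict transforms of the curves one after another, in an order that respects $t$. Away from all the $p_s$ the curves are disjoint and the order does not matter, so these schemes glue. The result is a nonsingular threefold $X$ with a proper birational morphism to $\PP^3$. Let $E_i\subset X$ be the irreducible exceptional surface over $C_i$, and let $e_i$ be the numerical class of a fiber of $E_i\to C_i$.

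\tpoint{Lemma}\label{fiber}{\em For $t=(i,j,l)\in\cT$, there is a point $x_t\in X$ lying on two irreducible proper curves of classes $e_i-e_j$ and $e_j-e_l$.}

\bpf Choose formal coordinates at $p_t$ in which $C_i=\{y=z=0\}$, $C_j=\{x=z=0\}$, and $C_l$ is tangent to $(1,1,0)$.

The first blow-up has a chart $(x,y,w)$ with $w=z/y$. There $E_i=\{y=0\}$, and the fiber over $p_t$ is $F_1=\{x=y=0\}$. The transform of $C_j$ is $\{x=w=0\}$. The transform of $C_l$ passes through the origin with tangent vector $(1,1,\beta)$, for some $\beta$.

The second blow-up has a chart $(x,y,v)$ with $v=w/x$. There $E_i=\{y=0\}$ and $E_j=\{x=0\}$, and they meet in the new fiber $F_2$. The transform of $F_1$ meets $F_2$ at $v=\infty$. The transform of $C_l$ meets $F_2$ at $v=\beta$, transversally to both $E_i$ and $E_j$. The third blow-up produces a curve $F_3$ over this last point.

At each stage, the exceptional surfaces already present are blown up at a nonsingular point of their fiber over $p_t$. So the fibers of $E_l$, $E_j$ and $E_i$ over $p_t$ are
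$$F_3,\qquad F_2+F_3,\qquad F_1+F_2+F_3.$$
Take $x_t=F_1\cap F_2$. \epf

\epoint{Proof of Theorem~\ref{threefold}} Let $U\subset X$ be a nonempty affine open set. Its complement is a divisor $D$, which is Cartier since $X$ is nonsingular. Choose a linear order in which $i\prec j$ whenever $D\cdot e_i>D\cdot e_j$.

Suppose $x_t\in U$, where $t=(i,j,l)$. The two curves of Lemma~\ref{fiber} are not contained in $D$, and they meet $D$ because they are proper. Hence $D\cdot e_i>D\cdot e_j>D\cdot e_l$, and the order respects $t$. By Lemma~\ref{orders}(a), no $N$ affine open sets contain all the $x_t$. So $\acn X\geq N$.

Any $r$ points of $X$ lie over at most $r$ of the $p_t$. By Lemma~\ref{orders}(b), one order respects all the triples concerned. Blowing up the curves globally in this order gives a projective variety, which agrees with $X$ away from the fibers over the other $p_s$. So the $r$ points lie in a quasiprojective open set, and hence in an affine one. \epf

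\section{Relation to homotopy type}\label{top}

In the analytic topology, the gap between stratifications and covers disappears.

\epoint{Proof of Theorem~\ref{homotopy}} Let $n=\dim X$ and $q=\asn X$, and take $X$ reduced. Each of the $q+1$ strata is a closed Stein subspace of an open subset of $X(\C)$. By Siu's theorem \cite{Siu}, every Stein subvariety of a complex space has a Stein open neighborhood. So $X(\C)$ is a union of $q+1$ Stein open sets.

We claim that any union of Stein open sets $U_0,\dots,U_j$ in $X(\C)$ has the homotopy type of a CW-complex of dimension at most $n+j$. For $j=0$ this is Hamm's theorem \cite{Ha}. For $j>0$, put $A=U_0\cup\cdots\cup U_{j-1}$. An intersection of two Stein open sets is Stein, so $A$ and $A\cap U_j$ are both unions of $j$ Stein open sets. The space $A\cup U_j$ is homotopy equivalent to the double mapping cylinder of $A\leftarrow A\cap U_j\to U_j$. By induction, we may replace these spaces by complexes of dimensions at most $n+j-1$, $n+j-1$ and $n$, and the maps by cellular maps. The cylinder then has dimension at most $n+j$, proving the claim.

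It remains to make the complex finite. By triangulating a compactification together with its boundary, we see that $X(\C)$ has the homotopy type of a finite complex. By Wall's theorem \cite[Theorem~F]{Wall}, a finite complex that is homotopy equivalent to a complex of dimension $e$ is homotopy equivalent to a finite complex of dimension at most $\max(e,3)$. This settles the case $n+q\geq3$. If $q=0$, the assertion is the theorem of Karchyauskas on affine varieties \cite{K}. The only case left is $n=q=1$, where the triangulation itself has dimension two. \epf

\section{Applications to moduli spaces of curves}\label{ms}

As in \cite{RV}, we work with coarse moduli spaces. The vanishing theorems are statements about the stacks, so we need to transfer them to the $K$-theory of a singular quotient.

\tpoint{Lemma}\label{quotient}{\em Let a finite group $G$ act on a nonsingular affine variety $T'$ over $\overline\Q$, and let $T=T'/G$. Then $K_0(T)\otimes\Q\to K_0(T')\otimes\Q$ is injective.}

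\bpf The cdh-cohomology of $\Omega^p$ on $T$ is computed by the $p$th Du Bois complex \cite{HJ}. For a finite quotient of a nonsingular variety, this complex is the coherent sheaf of invariant $p$-forms \cite[Section~5]{DB}. As $T$ is affine, $H^j_{\rm cdh}(T,\Omega^p)=0$ for $j>0$. (Over $\overline\Q$, absolute and relative forms agree.)

For a normal affine variety, \cite[Theorem~0.4]{CHWW} gives
$$K_0(T\times\A^1)/K_0(T)\cong\bigoplus_{p\geq1}H^p_{\rm cdh}(T,\Omega^p)\otimes t\Q[t].$$
So this group vanishes. The same argument applies to every $T\times\A^j$. Hence $T$ is $K_0$-regular, and $K_0(T)$ equals the homotopy $K$-group $KH_0(T)$ \cite[Proposition~1.5]{We}.

Finally, $KH\otimes\Q$ is represented by a Beilinson motive \cite{Ci,CD}. It therefore satisfies descent for quotients by finite groups \cite[Theorems~3.3.23 and~14.3.4]{CD}: we have $KH_0(T)\otimes\Q=(K_0(T')\otimes\Q)^G$. \epf

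Let $U$ be one of the following spaces, where $g,n\geq1$ ($g\geq2$ for $M_g$), and let $q$ be the number below it. The superscripts denote curves with rational tails, of compact type, and with at most $j$ components of genus zero.
$$
\begin{array}{c|ccccc}
U & M_g & M_{g,n} & M^{rt}_{g,n} & M^{ct}_{g,n} & \Mbar^{\leq j}_{g,n}\\ \hline
q & g-2 & g-1 & g-2+n & 2g-3+n & g-1+j
\end{array}
$$
These numbers are the bounds conjectured in \cite[Section~5]{RV}. The rational tautological ring of $U$ vanishes in degrees above $q$, by Looijenga \cite{L} for $M_g$ and by Theorem~$\star$ of \cite{GV} in the other cases. Call a line bundle on $U$ {\em tautological} if its class is a rational combination of $\lambda$, the $\psi_i$ and the boundary divisors.

\tpoint{Theorem}\label{motivic}{\em Suppose $q\geq2$, and let $L$ be a tautological line bundle on $U$. There is an $m>0$ such that the pullback of $L^m$ to any affine scheme over $U$ is generated by $q+1$ sections. Moreover $L^m$ is the pullback of $\oh(1)$ under a map $U\to\PP^q$ in the $\A^1$-homotopy category.}

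\bpf After replacing $L$ by a power, we may define $U$ and $L$ over $\overline\Q$. Write $U=U'/G$, with $U'$ a nonsingular quasiprojective variety mapping to the moduli stack and $G$ finite \cite{BP}. Let $T\to U$ be a Jouanolou torsor, that is, a torsor under a vector bundle whose total space is affine. Then $T'=T\times_UU'$ is nonsingular and affine, and $T=T'/G$.

The vanishing theorem gives $c_1(L)^{q+1}=0$ in $\CH(T')\otimes\Q$. (It holds over $\overline\Q$ because extension of the base field is injective on rational Chow groups.) By Lemma~\ref{quotient}, $\nu(L|_T)\leq q+1$. By Proposition~\ref{affine}, some $L^m|_T$ is generated by $q+1$ sections. These define a morphism $T\to\PP^q$, and $T\to U$ is an $\A^1$-equivalence. A morphism from an affine scheme to $U$ lifts to $T$, which gives the first assertion. \epf

\epoint{Proof of Theorem~\ref{moduli}} Part (a) is the case $U=M_g$ of Theorem~\ref{motivic}.

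(b) Since $M_{g,n}\to M_{g,1}$ is affine, we may assume $n=1$. The morphism $X=M_{g,1}|_S\to S$ is projective with one-dimensional fibers, and a multiple of $\psi$ is the class of a relatively ample line bundle $L$. Take the affine subscheme $Z$ of Lemma~\ref{cut}(a). Theorem~\ref{motivic} for $M_{g,1}$ gives $\gamma(L|_Z)\leq g$. So $\acn X\leq g$ by Lemma~\ref{cut}(b).

(c) Embed the Satake compactification of $M_g$ by a multiple of $\lambda$. Let $S$ be the complement of a general hypersurface of large degree containing the boundary. Then $S$ is affine, and $\lambda$ is torsion on $S$. The scheme $X$ contains proper curves, so $\asn X=1$ by Lemma~\ref{cut}(a).

Let $M^\circ\subset M_g$ be the nonsingular open set of curves without automorphisms. Put $S^\circ=S\cap M^\circ$, $D=M^\circ\setminus S^\circ$, and $i=\lfloor(g-1)/3\rfloor\geq2$. The complement of $M^\circ$ has codimension $g-2$, so $M^\circ$ and $M_g$ have the same rational cohomology in degrees at most $2i$. In these degrees it agrees with the polynomial ring $\Q[\kappa_1,\kappa_2,\dots]$, by Harer stability and the Madsen--Weiss theorem \cite{Wah,MW}.

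The hypersurfaces we used form a linear system that embeds $M^\circ$, so $D$ is a nonsingular general hyperplane section. By the Lefschetz theorem for quasiprojective varieties \cite[II.1.2]{GM}, the map $H^{2i-2}(M^\circ,\Q)\to H^{2i-2}(D,\Q)$ is an isomorphism. The Gysin sequence then shows that the kernel of $H^{2i}(M^\circ,\Q)\to H^{2i}(S^\circ,\Q)$ consists of the multiples of $[D]$, that is, of $\kappa_1$. Hence $\kappa_i\neq0$ on $S^\circ$, and so $\psi^{i+1}\neq0$ on the universal curve $X^\circ$ over $S^\circ$. The group $\Pic(M_{g,1})\otimes\Q$ is spanned by $\lambda$ and $\psi$ \cite{AC}, so $\Pic(X^\circ)\otimes\Q$ is spanned by $\psi$. Lemma~\ref{lower} gives $\acn X\geq i+1\geq g/3$.

For the last assertion, choose a finite surjection $S'\to S$ over which there is a universal curve $C$ with a section $p$. (Add a level structure, and then pass to a multisection given by Lemma~\ref{cut}(a).) The map $C\to X$ is finite and surjective. The open set $C\setminus p$ is affine. The bundle $\omega_{C/S'}(p)$ is relatively ample and trivial along $p$, so a high power has a section with no zero on $p$. Its nonvanishing locus is the second affine open set. \epf

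\epoint{What remains of Looijenga's conjecture}\label{left} Every divisor on $M_g$ is a rational multiple of $\lambda$. So \eqref{conj} requires $g-1$ sections of a power of the Hodge bundle with no common zero on $M_g$, and with affine nonvanishing loci. Theorem~\ref{motivic} produces such sections on the affine torsor $T$, so there is no homotopical obstruction to a morphism $M_g\to\PP^{g-2}$. We do not know how to make the sections constant along the fibers of $T\to M_g$. Lemma~\ref{cut} avoids this difficulty over an affine base, where sections may have arbitrary poles at infinity. On $M_g$ with $g\geq3$ they may not, because the Satake boundary has codimension two.

}

\end{document}
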